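\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\D{{\mathbb D}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Qbar{\overline{\mathbb Q}}
\newcommand\cM{\mathcal M}
\newcommand\Lbar{\overline L}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Counting PCF parameters]{Counting PCF parameters on subvarieties in spaces of quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give quantitative bounds for algebraic relations among the postcritically finite (PCF) parameters of $f_c(z)=z^2+c$. DeMarco and Mavraki classified the subvarieties of $\C^n$ in which PCF points are Zariski dense. We prove that if $X\subset\C^n$ is defined by polynomials of degree at most $d$, then the Zariski closure of its PCF points has $O\big(d^n(\log 2d)^{n(n-1)/2}\big)$ components. The exponent of $d$ is optimal. In particular, the largest number of PCF pairs on a plane curve of degree $d$ with no special component lies between $d^2$ and $O(d^2\log 2d)$. These bounds follow from a Bogomolov-type theorem of optimal order: outside an explicit class of linear subvarieties, the essential minimum of the critical height is at least $\eps_n/d$. The results extend to products of unicritical families of arbitrary degrees.
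\end{abstract}

\maketitle

\section{Introduction}

A parameter $c\in\C$ is called {\bf special} if the polynomial $f_c(z)=z^2+c$ is postcritically finite (PCF), meaning that $0$ is preperiodic for $f_c$. A point of $\C^n$ is special if each of its coordinates is. This article is about how many special points an algebraic set of given degree can contain.

We call a subvariety of $\C^n$ {\bf weakly special} if it is $\C^n$ or a nonempty intersection of hyperplanes of the forms $\{x_i=x_j\}$ and $\{x_i=c\}$ with $c\in\Qbar$. It is {\bf special} if, in addition, the constants $c$ that occur are special. Ghioca, Krieger, Nguyen, and Ye \cite{GKNY} showed that the special curves are the only irreducible curves in $\C^2$ with infinitely many special points. DeMarco and Mavraki extended this as follows.

\begin{theorem}\cite[Theorems 1.2 and 1.3]{DM}\label{DM}
The special points of an irreducible subvariety of $\C^n$ are Zariski dense in it exactly when the subvariety is special. Moreover, for each $d$, the supremum $M(d)$ of the number of special points on a plane curve of degree $d$ with no special component is finite.
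\end{theorem}

DeMarco, Mavraki, and Ye \cite{DMY} went on to prove uniform bounds for the number of components of the closure of the PCF locus, on subvarieties of bounded degree in moduli spaces of rational maps. For recent uniform results on the dynamical Manin--Mumford problem, see \cite{GT} and \cite{JY}. To our knowledge, no upper bound for the growth of $M(d)$, or of its analogues in higher dimension, was known. Our first theorem determines this growth up to a power of $\log d$.

\begin{theorem}\label{count}
For each $n\ge2$ there is a constant $K_n$ with the following property. If $X\subset\C^n$ is defined by polynomials of degree at most $d$, then the Zariski closure of the set of special points of $X$ is a union of at most
$$K_n\,d^n(\log 2d)^{n(n-1)/2}$$
special subvarieties.
\end{theorem}

A grid of $d^n$ special points shows that the exponent of $d$ cannot be lowered. For curves we obtain:

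\begin{cor}\label{curves}
For every $d\ge1$ we have $d^2\le M(d)\le K_2\,d^2\log 2d$.
\end{cor}

\noindent
The upper bound $d(d+3)/2$ was proved in \cite[Theorem 1.4]{DM} for curves outside an unspecified proper closed subset of the Chow variety. Corollary \ref{curves} applies to every curve with no special component.

We deduce these results from a theorem on points of small height. For $c\in\Qbar$, let $h(c)=\hat h_{f_c}(c)$ be the canonical height of the critical value, and put $h(c_1,\dots,c_n)=\sum_i h(c_i)$. This is twice the height $h_{\rm crit}$ of \cite{DM}. It is nonnegative, and its zeros are the special points.

\begin{theorem}\label{small}
For each $n\ge2$ there are constants $\eps_n>0$ and $K_n'$ with the following property. Let $X\subset\C^n$ be defined by polynomials over $\Qbar$ of degree at most $d$, and let $V$ be an irreducible component of $X$ that is not weakly special. Then there is a polynomial over $\Qbar$ of degree at most $K'_n\,d\log 2d$ that does not vanish identically on $V$, and that vanishes at every $P\in V(\Qbar)$ with
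$$h(P)\le \eps_n/d.$$
\end{theorem}

\noindent
The order $1/d$ of the height bound is optimal for every $n$; see Example \ref{sharp height}. Theorem \ref{small} implies the qualitative statement \cite[Theorem 2.1]{DM} that only special subvarieties carry generic sequences of small points.

The models for these statements come from algebraic tori. There, torsion points were counted by Beukers and Smyth \cite{BS} and Mart\'inez \cite{Ma}, and small points were treated by Amoroso and David \cite{AD} and Amoroso and Viada \cite{AV}. The height bounds in \cite{AD,AV} lose a power of $\log d$. All of these proofs use the group law, which has no counterpart on the parameter line.

Our main new ingredient is a lower bound for the height on a curve in terms of its genus (Theorem \ref{gap}). The arithmetic Hodge index theorem reduces it to a lower bound for a Dirichlet energy. To prove the latter, we puncture the curve along fibers of an iterate of the critical orbit and pass to the universal cover. Too little energy would produce, in the limit, a conformal map between two different quadratic Julia sets. The passage from parameter space to the dynamical plane goes back to Tan Lei \cite{Tan}, and Ji and Xie combined it with the rigidity of Julia sets in \cite{JX:DAO}. Genus bounds are used in a related way in their work on small curves \cite{JX:genus}, and energy estimates are the basis of the uniform bounds in \cite{DKY}.

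We have not been able to remove the logarithms from Theorem \ref{count}. They enter at one place, an application of Siegel's lemma in \S\ref{upper}. Our constants are also not explicit, because the energy estimate is proved by compactness.

\begin{question}
Is $M(d)=O(d^2)$?
\end{question}

\bigskip\noindent{\bf Outline.} Section \ref{sec gap} contains the height bound for curves. We prove Theorem \ref{small} in Section \ref{sec small}. In Section \ref{sec count} we deduce Theorem \ref{count} and Corollary \ref{curves}, give examples of sharpness, and treat real curves. Section \ref{sec uni} extends the results to the families $z^\ell+c$.

\section{A height gap for curves}\label{sec gap}

The goal of this section is the following theorem.

\begin{theorem}\label{gap}
There is an absolute constant $\eps_0>0$ with the following property. Let $Y$ be a smooth, irreducible, projective curve of genus $g$ over $\Qbar$, and let $x\ne y$ be rational functions on $Y$ of degrees $p,q\ge1$. Then
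$$h(y(P))\ge \eps_0\,\frac{q}{g+p+q}$$
for all but finitely many $P\in Y(\Qbar)$ such that $x(P)$ is special.
\end{theorem}

\subsection{The critical height}
Let $\cM$ be the Mandelbrot set, and normalize $dd^c=\frac1{2\pi}\Delta$. The escape rate $G_c(z)=\lim 2^{-m}\log^+|f_c^m(z)|$ is continuous in $(c,z)$, and $\mu_c=dd^cG_c$ is the measure of maximal entropy of $f_c$, with support the Julia set $J_c$. The function $G(c)=G_c(c)$ is the Green function of $\cM$. It equals $\log|c|+o(1)$ at infinity, and $\mu=dd^cG$ is a probability measure with support $\partial\cM$. These measures have continuous potentials, and so no atoms.

The polynomial $a_m(c)=f_c^m(c)\in\mathbb Z[c]$ is monic of degree $2^m$, and
\begin{equation}\label{scale}
2^mG(c)=G_c(a_m(c)).
\end{equation}
For all $c\in\C$ and $m\ge0$ we have
\begin{equation}\label{am}
|a_m(c)|\le 2e^{2^mG(c)}\qquad\text{and}\qquad 2^mG(c)\le\log^+|a_m(c)|+\log4.
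\end{equation}
The first inequality holds on $\cM$, and hence everywhere by the maximum principle. For the second, put $\rho=\max(2,|a_m(c)|)$. Then $|c|\le\rho$, so $G_c(z)\le\log2\rho$ for $|z|\le\rho$, and we apply \eqref{scale}.

For a place $v$ of a number field $K$, put $n_v=[K_v:\Q_v]/[K:\Q]$. Let $\lambda_v=G$ if $v$ is archimedean and $\lambda_v=\log^+|\cdot|_v$ otherwise. Then $h(c)=\sum_vn_v\lambda_v(c)$ for $c\in K$. At a finite place, $\log^+|a_m(c)|_v=2^m\lambda_v(c)$. Writing $h_W$ for the Weil height, we get from \eqref{am} that
\begin{equation}\label{weil}
|h_W(a_m(c))-2^mh(c)|\le\log4.
\end{equation}

Let $\Lbar$ be the line bundle $\mathcal O(1)$ on $\mathbb P^1$ with the metrics $-\log\|1\|_v=\lambda_v$. These are continuous and semipositive. The associated height is $h$, extended by $h(\infty)=0$. We normalize arithmetic intersection numbers so that they do not depend on the field, and we use three standard facts about integrable adelic line bundles $\overline N,\overline N'$ on a smooth projective curve.
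\begin{enumerate}
\item[(I)] For a nonzero rational section $s$ of $N$, one has \cite{CLT}
$$\overline N\cdot\overline N'=h_{\overline N'}(\operatorname{div}s)-\sum_vn_v\int\log\|s\|_v\;c_1(\overline N')_v.$$
\item[(H)] If $\deg N=0$, then $\overline N^2\le0$. This is the Hodge index theorem of Faltings and Hriljac; see \cite{YZ}.
\item[(Z)] If $\overline N$ is semipositive and $\deg N>0$, then $\liminf h_{\overline N}(P_i)\ge\overline N^2/(2\deg N)$ for every sequence of distinct points $P_i$ \cite[Theorem 1.10]{Zh}.
\end{enumerate}
Since $\lambda_v$ vanishes on the support of $c_1(\Lbar)_v$, formula (I) with $s=1$ gives $\Lbar^2=0$.

\subsection{Rigidity of Julia sets}
We need the following combination of known results.

\begin{theorem}\label{rigid}
Let $c,c'\in\partial\cM$, and let $\phi$ be an injective holomorphic function on a disk centered at a point of $J_c$. If $\phi^*\mu_{c'}$ is a positive multiple of $\mu_c$ on this disk, then $c=c'$.
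\end{theorem}

\begin{proof}
Near the center of the disk, $\phi$ identifies $J_c$ with $J_{c'}$. The only parameter in $\partial\cM$ for which $f_c$ is exceptional (conjugate to a power map or a Chebyshev polynomial) is $-2$. If one of $c,c'$ is $-2$, then the maximal entropy measure of the other map is locally absolutely continuous with respect to length on an analytic arc. By Zdunik's theorem \cite{Zd} that map is exceptional too, so $c=c'$.

Suppose neither map is exceptional. Ji and Xie \cite[Theorem 1.7]{JX:rigid}, extending \cite{DFG} and \cite{Lu}, proved that the graph of such a $\phi$ lies in an irreducible algebraic curve that is preperiodic under $(f_c^a,f_{c'}^b)$ for some $a,b\ge1$. This curve dominates both factors, so it contains infinitely many preperiodic points of $(f_c,f_{c'})$. By \cite[Theorem 1.4]{GNY}, such a curve exists for non-exceptional maps $z^\ell+c$ and $z^{\ell'}+c'$ only if $\ell=\ell'$ and $c^{\ell-1}=(c')^{\ell-1}$. Hence $c=c'$.
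\end{proof}

\subsection{An energy estimate}
Let $x,y$ be meromorphic functions of degrees $p,q\ge1$ on a compact Riemann surface $Y$ of genus $g$. Put $\nu_x=x^*\mu/p$ and $\nu_y=y^*\mu/q$. There is a continuous function $u$ on $Y$, unique up to a constant, with $dd^cu=\nu_x-\nu_y$. Its energy
$$E=\int_Ydu\wedge d^cu=-\int_Yu\,dd^cu$$
is finite and nonnegative.

\begin{prop}\label{energy}
For each $\eta>0$ there is $\kappa>0$, independent of $(Y,x,y)$, such that if the set $T=\{|x-y|\ge\eta\}$ has $\nu_x(T)\ge1/2$, then
$$E\ge\frac{\kappa}{g+p+q}.$$
\end{prop}

\begin{proof}
Suppose there is a sequence of triples $(Y,x,y)$ with $\nu_x(T)\ge1/2$ and $(g+p+q)E\to0$. We omit the index of the sequence. Choose positive numbers $R$ and $\tau$ with
$$R/(g+p+q)\to\infty,\qquad RE\le\tau^2,\qquad\tau\to0.$$
Define integers $m,m'$ by requiring that $2^mp$ and $2^{m'}q$ lie in $[R,2R)$. Then $m,m'\to\infty$, and the functions
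$$z=a_m\circ x,\qquad w=a_{m'}\circ y$$
have degree less than $2R$. Remove from $Y$ every point at which one of $x,y,z,w$ takes a value in $\{0,1,\infty\}$. The resulting surface $U$ is hyperbolic and has $O(R)$ punctures. By the Gauss--Bonnet formula its hyperbolic area is $A(U)=O(R)$.

We first choose a base point. For $P\in U$, let $\pi_P:\D\to U$ be a universal covering with $\pi_P(0)=P$, and write $\D_t=\{|\zeta|<t\}$. Every finite positive measure $\alpha$ on $U$ satisfies
\begin{equation}\label{unfold}
\int_U(\pi_P^*\alpha)(\D_t)\,dA(P)=A(\D_t)\,\alpha(U),\qquad 0<t<1.
\end{equation}
Indeed, $k(P,Q)=\#\big(\pi_P^{-1}(Q)\cap\D_t\big)$ counts the geodesic segments from $P$ to $Q$ that are shorter than the hyperbolic radius of $\D_t$. So $k$ is symmetric, its integral in either variable is $A(\D_t)$, and \eqref{unfold} follows from Fubini's theorem.

Apply this to $\alpha=R\,\nu_x|_T$, of mass at least $R/2$, and to $\beta=R^2\,du\wedge d^cu$, of mass at most $R\tau^2$. Since $A(U)=O(R)$, the mean value over $U$ of
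$$(\pi_P^*\alpha)(\D_{1/4})-\tau^{-1}(\pi_P^*\beta)(\D_{1/2})$$
is eventually larger than a fixed $\kappa_0>0$. We may therefore choose $\pi=\pi_P$ with
\begin{equation}\label{base}
(\pi^*\alpha)(\D_{1/4})\ge\kappa_0+\tau^{-1}(\pi^*\beta)(\D_{1/2}).
\end{equation}

From now on we view $x,y,z,w,u$ as functions on $\D$ by composing with $\pi$. The first four omit $0$, $1$, and $\infty$. By Montel's theorem, after passing to a subsequence, they converge locally uniformly to limits $x_\infty,y_\infty,z_\infty,w_\infty$, each holomorphic or identically $\infty$. We may also assume that $R/(2^mp)\to\rho$ and $R/(2^{m'}q)\to\rho'$, with $\rho,\rho'\in[1/2,1]$.

By \eqref{base}, there is a point of $\D_{1/4}$ at which $x\in\partial\cM$, and at this point $|x|,|z|\le2$. So $x_\infty$ and $z_\infty$ are holomorphic, and $x_\infty$ takes a value in $\partial\cM$. By \eqref{scale}, $G(x)=2^{-m}G_x(z)\to0$ locally uniformly, so $x_\infty(\D)\subset\cM$. The open mapping theorem now shows that $x_\infty$ is a constant $c\in\partial\cM$. Consequently
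$$R\,\pi^*\nu_x=\frac R{2^mp}\,dd^c\big(G_x(z)\big)\longrightarrow\gamma:=\rho\,dd^c(G_c\circ z_\infty)$$
weakly on $\D$. In particular the left side of \eqref{base} is bounded, and we conclude that
$$\gamma(\overline{\D}_{1/4})\ge\kappa_0\qquad\text{and}\qquad(\pi^*\beta)(\D_{1/2})\to0.$$

The second statement says that the gradient of $Ru$ tends to $0$ in $L^2(\D_{1/2})$. Hence $R\,\pi^*(\nu_x-\nu_y)=dd^c(Ru)\to0$ as distributions on $\D_{1/2}$, and so $R\,\pi^*\nu_y\to\gamma$ there. Since $\gamma$ is nonzero on $\D_{1/2}$, this disk eventually contains a point at which $y\in\partial\cM$. The argument of the previous paragraph then applies to $y$ and $w$. It shows that $y_\infty$ is a constant $c'\in\partial\cM$, that $w_\infty$ is holomorphic, and that
$$\rho\,dd^c(G_c\circ z_\infty)=\gamma=\rho'\,dd^c(G_{c'}\circ w_\infty)\quad\text{on }\D_{1/2}.$$

Thus $z_\infty$ and $w_\infty$ are nonconstant. As $\gamma$ has no atoms, its support contains a point of $\D_{1/2}$ near which both are injective. Theorem \ref{rigid}, applied to $\phi=w_\infty\circ z_\infty^{-1}$, gives $c=c'$. But $\pi(\D_{1/4})$ meets $T$ by \eqref{base}, so $|c-c'|\ge\eta$. This is a contradiction.
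\end{proof}

\subsection{Proof of Theorem \ref{gap}}
Let $Y,x,y$ be defined over a number field $K$, and put $\langle x,y\rangle=x^*\Lbar\cdot y^*\Lbar$. Note that $(x^*\Lbar)^2=(y^*\Lbar)^2=0$. We will show that
\begin{equation}\label{pairing}
\langle x,y\rangle\ge2\eps_0\,\frac{pq}{g+p+q}
\end{equation}
for an absolute constant $\eps_0\in(0,1/2]$. We may assume $\langle x,y\rangle\le p$, since otherwise \eqref{pairing} is clear. We write $\operatorname{avg}_\sigma$ for the average over the embeddings $\sigma:K\to\C$.

The difference $x-y$ defines a nonzero global section $s$ of $x^*L\otimes y^*L$, with
$$\|s\|_v=|x-y|_v\,e^{-\lambda_v(x)-\lambda_v(y)}.$$
This is at most $1$ at the finite places, and at most $4$ at the archimedean places by \eqref{am} with $m=0$. Apply (I) to $s$, with $\overline N'=x^*\Lbar$. Since the divisor of $s$ has nonnegative height, we find
$$\operatorname{avg}_\sigma\int\log\frac4{\|s\|_\sigma}\,d\nu_{x,\sigma}\le\frac{\langle x,y\rangle}p+\log4<3.$$
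The integrands are nonnegative, so the integral is at most $6$ for at least half of the embeddings. For each such $\sigma$, we have $|x-y|\ge\|s\|_\sigma\ge4e^{-12}$ on a set of $\nu_{x,\sigma}$-measure at least $1/2$. Proposition \ref{energy}, with $\eta=4e^{-12}$, gives
$$\operatorname{avg}_\sigma E_\sigma\ge\frac{\kappa}{2(g+p+q)}.$$

Now $\overline N=q\,x^*\Lbar-p\,y^*\Lbar$ has degree $0$, and its curvature at $\sigma$ is $pq\,dd^cu_\sigma$. Multiplying its archimedean metrics by $e^{pq\,u_\sigma}$ gives a bundle $\overline N_0$ with zero curvature at those places. By (I) and (H),
$$-2pq\,\langle x,y\rangle=\overline N^2=\overline N_0^2-(pq)^2\operatorname{avg}_\sigma E_\sigma\le-(pq)^2\operatorname{avg}_\sigma E_\sigma.$$
This proves \eqref{pairing} with $\eps_0=\min(1/2,\kappa/8)$.

Finally, let $P_i$ be distinct points with $x(P_i)$ special. For each integer $t\ge1$, inequality (Z) for $t\,x^*\Lbar+y^*\Lbar$ gives
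$$\liminf h(y(P_i))\ge\frac{t\,\langle x,y\rangle}{tp+q}.$$
Letting $t\to\infty$, we see that the lower limit is at least $2\eps_0q/(g+p+q)$. The theorem follows. \qed

\begin{remark}
If $Y$ is the normalization of a plane curve with coordinates $x,y$, then $g\le(p-1)(q-1)$, and \eqref{pairing} gives $\langle x,y\rangle\ge\eps_0$. So the height of a plane curve that is not weakly special is bounded below independently of its degree.
\end{remark}

\section{Proof of Theorem \ref{small}}\label{sec small}

Throughout this section, $X\subset\C^n$ is defined by polynomials over $\Qbar$ of degree at most $d$, and $V$ is an irreducible component of $X$ of dimension $r$. We call $I\subset\{1,\dots,n\}$ a {\bf base} if the coordinates $x_I=(x_i)_{i\in I}$ form a transcendence basis of $\Qbar(V)$. In that case we put $\delta_I=[\Qbar(V):\Qbar(x_I)]$. Constants implied by $\ll$ depend only on $n$.

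We will estimate the height of a general point $P\in V$ with $x_I(P)$ special in two ways. The lower bound comes from Theorem \ref{gap}. The upper bound holds whenever the conclusion of Theorem \ref{small} fails.

\subsection{Interpolation}
The next lemma is a standard interpolation statement (compare \cite{CP}); we include a proof by residues.

\begin{lemma}\label{interp}
If $I$ is a base, then the polynomials of degree at most $nd$ in the coordinates $x_l$, $l\notin I$, span $\Qbar(V)$ over $\Qbar(x_I)$.
\end{lemma}

\begin{proof}
Let $Z\subset\C^t$ be defined by polynomials of degree at most $d$, and let $P$ be an isolated point of $Z$. We first construct a polynomial $Q$ of degree at most $td$ with $Q(P)=1$ that vanishes on $Z\setminus\{P\}$.

Choose linear combinations $F_1,\dots,F_t$ of the equations of $Z$ that have $P$ as an isolated common zero. Write
$$F_a(y)-F_a(x)=\sum_bF_{ab}(x,y)(y_b-x_b),\qquad\deg F_{ab}<d,$$
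put $B=\det(F_{ab})$, and define $Q$ as the Grothendieck residue
$$Q(x)=\operatorname{Res}_{y=P}\frac{B(x,y)\,dy_1\wedge\dots\wedge dy_t}{F_1(y)\cdots F_t(y)}.$$
The transformation law for residues \cite[Ch.~5]{GH} gives $Q(P)=1$. If $P'\in Z\setminus\{P\}$, then by Cramer's rule $(y_b-P'_b)B(P',y)$ lies in the ideal $(F_1,\dots,F_t)$ for every $b$. One of the factors $y_b-P'_b$ is a unit at $P$, so $Q(P')=0$.

Now let $Z$ be the fiber of $X$ over a point of $\C^I$ whose coordinates are algebraically independent over $\Qbar$. The $\delta_I$ points of $V$ in this fiber lie on no other component of $X$, so they are isolated in $Z$. By the above, there are $\delta_I$ monomials of degree at most $nd$ in the $x_l$, $l\notin I$, that are linearly independent as functions on these points. They are then linearly independent over $\Qbar(x_I)$.
\end{proof}

In \S\ref{lower} and \S\ref{upper} we assume that
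\begin{equation}\label{standing}
V\ne\C^n\text{, and }V\text{ lies in no weakly special hyperplane.}
\end{equation}
In particular $1\le r<n$.

\subsection{The lower bound}\label{lower}

\begin{prop}\label{prop lower}
Put $\eps'=\eps_0/(2n^2)$. For every base $I$, the points $P\in V(\Qbar)$ with $x_I(P)$ special and $h(P)\ge\eps'/d$ are Zariski dense in $V$.
\end{prop}

\begin{proof}
Fix $j\notin I$. Since $x_j$ is nonconstant, the irreducible relation between $x_I$ and $x_j$ involves some $x_i$ with $i\in I$. With $I_0=I\setminus\{i\}$, the set $J=I_0\cup\{j\}$ is then also a base.

Let $B$ be a proper closed subset of $V$; we must find a point as in the statement outside $B$. Enlarge $B$ so that it contains the intersections of $V$ with the other components of $X$ and with the hyperplanes $\{x_k=x_l\}$, and so that the projections to $\C^I$ and $\C^J$ have finite fibers on $V\setminus B$. Special points are Zariski dense in $\C^{I_0}$, and $\dim B\le r-1=\#I_0$. So there is a special $\xi\in\C^{I_0}$ over which the fiber of $V$ is a nonempty curve and the fiber of $B$ is finite.

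Let $\Gamma$ be an irreducible component of this curve, and let $Y$ be its smooth projective model, of genus $g$. Then $\Gamma$ is a component of the fiber of $X$ over $\xi$, and $x_i$ and $x_j$ are nonconstant on $Y$. Put $x=x_i$, of degree $p$. Let $y$ be a coordinate $x_l$, $l\notin I$, whose degree $q$ on $Y$ is maximal. Then $q\ge1$ and $x\ne y$.

We bound $g+p$ in terms of $q$. The sum $D$ of the polar divisors of the $x_l$, $l\notin I$, has degree at most $nq$. By Lemma \ref{interp} applied to $\Gamma$, there is a basis $w_1,\dots,w_p$ of $\Qbar(Y)$ over $\Qbar(x)$ with poles bounded by $ndD$. The functions $x^aw_b$ with $0\le a\le k$ are linearly independent and have poles bounded by $k\,(x)_\infty+ndD$. For large $k$, the Riemann--Roch theorem gives
$$(k+1)p\le kp+n^2dq+1-g.$$
Hence $g+p+q\le2n^2dq$. By Theorem \ref{gap}, all but finitely many of the infinitely many points $P\in\Gamma$ with $x(P)$ special satisfy $h(P)\ge h(y(P))\ge\eps'/d$. Only finitely many of them lie in $B$.
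\end{proof}

\subsection{The upper bound}\label{upper}
We use two classical tools. By Chardin's bound \cite{Ch}, the restrictions to $V$ of the polynomials of degree at most $k$ form a space of dimension at most $\binom{k+r}r\deg V$.

The second tool is the absolute Siegel lemma. Let $h_2$ be the projective height on $\Qbar^N\setminus\{0\}$ defined with the Euclidean norm at the archimedean places. Suppose a family of nonzero linear forms on $\Qbar^N$ has rank at most $N/2$, and each form has height $h_2$ at most $H$. Then the forms have a common zero $u\ne0$ with
\begin{equation}\label{siegel}
h_2(u)\le H+\tfrac12\log N+1.
\end{equation}
Indeed, by \cite[Lemme 4.7]{DP}, a subspace $S$ contains a nonzero vector of height at most $h_2(S)/\dim S+\frac12\log\dim S+1$. The common kernel $S$ has $\dim S\ge N/2$, and $h_2(S)\le NH/2$ by duality and Hadamard's inequality.

The argument below adapts Siegel's method for comparing the heights of two functions on a curve; see \cite{Ha} for a quantitative version of that method.

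\begin{prop}\label{prop upper}
There is a constant $A=A(n)$ with the following property. Let $I$ be a base with $\delta_I$ maximal, let $k\ge2n^2d$ be a power of $2$, and let $\Sigma=\{P\in V(\Qbar):h(P)\le\theta\}$. Suppose that every polynomial over $\Qbar$ of degree at most $Ak$ that vanishes on $\Sigma$ vanishes on $V$. Then, outside a proper closed subset of $V$, every $P\in V(\Qbar)$ with $x_I(P)$ special satisfies
$$h(P)\le A\left(\theta+\frac{\log k}k\right).$$
\end{prop}

\begin{proof}
For $t\ge0$, let $b_t$ be the product of the $a_m$ over the powers $2^m$ occurring in the binary expansion of $t$. Then $b_t\in\mathbb Z[c]$ is monic of degree $t$, and by \eqref{am},
\begin{equation}\label{bt}
|b_t(c)|_v\le(t+1)\,e^{t\lambda_v(c)},
\end{equation}
where the factor $t+1$ can be omitted at finite places. For a multi-index $\alpha$ put $b_\alpha=\prod_lb_{\alpha_l}(x_l)$. The $b_\alpha$ with $|\alpha|\le t$ form a basis of the polynomials of degree at most $t$.

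Write $\delta=\delta_I$. By Lemma \ref{interp}, $\Qbar(V)$ has a basis $w_1,\dots,w_\delta$ over $\Qbar(x_I)$ consisting of polynomials $b_\alpha$, with $|\alpha|\le nd$ and $\alpha$ supported outside $I$. Put $s=2(2n(n+1))^n$. Let $\Phi$ be the set of products $b_\beta w_t$, where $1\le t\le\delta$ and $\beta$ is supported on $I$ with all entries less than $sk$. These $\delta(sk)^r$ polynomials are linearly independent on $V$.

Fix $j\notin I$ and put $\psi=b_k(x_j)$. This is $a_m(x_j)$, where $k=2^m$. For a vector $u=(u_{a,\phi})$ with $N=(s+1)\delta(sk)^r$ entries, set
$$Q_u=\sum_{a=0}^sR_a\psi^a,\qquad R_a=\sum_{\phi\in\Phi}u_{a,\phi}\,\phi.$$
The degree of $Q_u$ is at most $k':=(n+1)sk$. We will take $A\ge(n+1)s$.

By B\'ezout's theorem in $(\mathbb P^1)^n$ and the maximality of $\delta$, we have $\deg V\le r!\sum_{I'}\delta_{I'}\le n^r\delta$, where the sum is over all bases. So the linear forms $u\mapsto Q_u(P)$, for $P\in\Sigma$, have rank at most
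$$\binom{k'+r}r\deg V\le(2k')^rn^r\delta\le N/2.$$
Also $\delta\le\deg V\le d^n$, so $\log N\ll\log k$. By \eqref{bt}, each of these forms has height $\ll\log k+k\theta$. Then \eqref{siegel} provides $u\ne0$ with
$$h_2(u)\ll\log k+k\theta$$
such that $Q_u$ vanishes on $\Sigma$. By hypothesis, $Q_u$ vanishes on $V$.

Since $\Phi$ is linearly independent on $V$, the $R_a$ do not all vanish on $V$. Let $P\in V(\Qbar)$ lie outside their common zero set. Then $\psi(P)$ is a root of the nonzero polynomial $\sum_aR_a(P)T^a$, so
$$h_W(\psi(P))\le h_W\big(R_0(P):\dots:R_s(P)\big)+\log2.$$
Suppose now that $x_I(P)$ is special. Then $\lambda_v(x_i(P))=0$ for all $i\in I$ and all $v$. The $R_a$ have degree at most $nd$ in the remaining coordinates, so \eqref{bt} gives
$$h_W\big(R_0(P):\dots:R_s(P)\big)\le h_2(u)+\log\big(N(k'+1)^n\big)+nd\,h(P).$$
Together with \eqref{weil}, these inequalities show that
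$$k\,h(x_j(P))-nd\,h(P)\ll\log k+k\theta.$$
Summing over $j\notin I$, we obtain $(k-n^2d)\,h(P)\ll\log k+k\theta$ outside a proper closed subset of $V$. As $k\ge2n^2d$, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{small}}
We argue by induction on $n$. For $n=1$ every irreducible subvariety over $\Qbar$ is weakly special, and there is nothing to prove.

Suppose $V$ lies in a weakly special hyperplane $\Pi$. Forgetting one coordinate identifies $\Pi$ with $\C^{n-1}$. This identification respects weakly special subvarieties and does not increase $h$, and $V$ is a component of $X\cap\Pi$. So the inductive hypothesis applies, provided that $\eps_n\le\eps_{n-1}$ and $K_n'\ge K'_{n-1}$.

We may therefore assume \eqref{standing}. Take $\eps_n\le\eps'/(2A)$ and $\theta=\eps_n/d$. Let $k$ be the power of $2$ in the interval $[Kd\log2d,\,2Kd\log2d)$. If $K=K(n)$ is large enough, then for all $d\ge1$ we have
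$$k\ge2n^2d\qquad\text{and}\qquad A\,\frac{\log k}k<\frac{\eps'}{2d}.$$
The conclusion of Proposition \ref{prop upper} would now contradict Proposition \ref{prop lower}. So its hypothesis fails: some polynomial of degree at most $Ak\le2AKd\log2d$ vanishes on $\Sigma$ but not on $V$. \qed

\section{Upper bounds on the number of special points}\label{sec count}

\subsection{Proof of Theorem \ref{count}}
We prove a stronger statement about small points. It follows from Theorem \ref{small} by the descent argument of Amoroso and Viada \cite{AV}; see also \cite{Ma}.

\begin{theorem}\label{count small}
For each $n\ge2$ there are constants $\eps_n''>0$ and $K_n$ with the following property. If $X\subset\C^n$ is defined by polynomials over $\Qbar$ of degree at most $d$, then the points $P\in X(\Qbar)$ with
$$h(P)\le\frac{\eps_n''}{d\,(\log2d)^{n-2}}$$
lie in a union of at most $K_n\,d^n(\log2d)^{n(n-1)/2}$ weakly special subvarieties contained in $X$.
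\end{theorem}

\begin{proof}
We may assume $K'_n\ge2$. Put $d_1=d$ and $d_{j+1}=\lceil K'_nd_j\log2d_j\rceil$. This sequence increases, and $d_j\ll d(\log2d)^{j-1}$ for $j\le n$. It is enough to cover the set
$$\Sigma=\{P\in X(\Qbar):h(P)\le\eps_n/d_{n-1}\}.$$
All varieties and polynomials in this proof are defined over $\Qbar$.

Let $V$ be an irreducible variety of codimension $t<n$ that lies in no weakly special subvariety of $X$. We claim that some polynomial of degree at most $d_{t+1}$ vanishes on $\Sigma\cap V$ but not on $V$.

If $V\not\subset X$, one of the equations of $X$ will do. Suppose then that $V\subset X$ and that the claim is false. Let $X_j$ be the common zero set of the polynomials of degree at most $d_j$ that vanish on $V$, so that
$$\C^n\ne X\supset X_1\supset X_2\supset\dots\supset V.$$
For $j\le t$, let $W$ be a component of $X_j$ containing $V$. It is not weakly special. Theorem \ref{small} gives a polynomial of degree at most $d_{j+1}$ that vanishes on $\Sigma\cap W$ but not on $W$. By our assumption this polynomial vanishes on $V$, so $W\not\subset X_{j+1}$. It follows by induction that, for $j\le t+1$, every component of $X_j$ containing $V$ has codimension at least $j$. For $j=t+1$ this is impossible, and the claim is proved.

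We now define finite families $\mathcal F_t$ of irreducible varieties of codimension $t$, starting from $\mathcal F_0=\{\C^n\}$. If $V\in\mathcal F_t$ lies in a weakly special subvariety of $X$, we record one such subvariety. If it does not and $t<n$, we intersect $V$ with the hypersurface given by the claim and put the components in $\mathcal F_{t+1}$. A member of $\mathcal F_n$ that lies in $X$ is a point, and so is itself weakly special. Thus the recorded subvarieties cover $\Sigma$. By B\'ezout's theorem, the degrees of the members of $\mathcal F_t$ sum to at most $d_1\cdots d_t$. The number of recorded subvarieties is therefore at most
$$(n+1)\,d_1\cdots d_n\ll d^n(\log2d)^{n(n-1)/2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Expand the coefficients of the equations of $X$ in a basis of $\C$ over $\Qbar$. This gives a set $X'\subset X$, defined over $\Qbar$ in degree at most $d$, with the same algebraic points as $X$. Special points are algebraic of height $0$, so Theorem \ref{count small} for $X'$ covers them by the stated number of weakly special subvarieties of $X$. Discard those that contain no special point. The others are special, and special points are Zariski dense in each of them.
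\end{proof}

\subsection{Sharpness; proof of Corollary \ref{curves}}
The special subvarieties of a plane curve with no special component are points, so Theorem \ref{count} gives the upper bound in Corollary \ref{curves}. The next example gives the lower bound.

\begin{example}
Let $F$ be a polynomial of degree $d$ whose roots are distinct and special. The curve $F(x)=2F(y)$ has degree $d$ and passes through $d^2$ special points. It contains no horizontal or vertical line, and it does not contain the diagonal. In $\C^n$, the equations $F(x_1)=\dots=F(x_n)=0$ define $d^n$ isolated special points.
\end{example}

\begin{example}\label{sharp height}
For $m\ge1$, the hypersurface $V=\{x_2=a_m(x_1)\}\subset\C^n$ is irreducible of degree $d=2^m$, and it is not weakly special. The points $P\in V$ with $x_2,\dots,x_n$ special are Zariski dense. A special parameter has Weil height at most $\log2$, so by \eqref{weil} these points satisfy
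$$h(P)=h(x_1(P))\le\frac{\log8}d.$$
Hence the order of the height bound in Theorem \ref{small} cannot be improved.
\end{example}

\subsection{Real algebraic curves}
Theorem \ref{count} also gives a rate for the uniform bound on real curves proved in \cite{DM}.

\begin{cor}
A real algebraic curve of degree $d$ in $\mathbb R^2=\C$ that does not contain the real axis passes through at most $K_2\,d^2\log2d$ PCF parameters.
\end{cor}

\begin{proof}
As in \cite[\S5]{DM}, write the equation as $F(c,\bar c)=0$ with $\deg F=d$. Each PCF solution gives a special point $(c,\bar c)$ on the complex curve $F=0$, and this curve does not contain the diagonal. Its special subvarieties are therefore points, horizontal lines, or vertical lines. Each of these contains at most one point of the form $(c,\bar c)$.
\end{proof}

\section{Unicritical polynomials}\label{sec uni}

Fix integers $\ell_1,\dots,\ell_n\ge2$, and let the $i$-th coordinate of $\C^n$ parametrize the family $z^{\ell_i}+c$. Define special parameters and the height $h$ in each coordinate using the corresponding family. In the definition of (weakly) special subvarieties, replace the hyperplanes $\{x_i=x_j\}$ by the hyperplanes $\{x_i=\zeta x_j\}$ with $\ell_i=\ell_j$ and $\zeta^{\ell_i-1}=1$.

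\begin{theorem}
Theorems \ref{count}, \ref{small}, and \ref{count small} hold in this setting, with constants depending on $\ell_1,\dots,\ell_n$.
\end{theorem}

\begin{proof}
We list the changes. For the family $z^\ell+c$, the polynomial $a_m$ has degree $\ell^m$ and is bounded by $2$ on the connectedness locus. So \eqref{scale}, \eqref{am}, and \eqref{weil} hold with $\ell^m$ in place of $2^m$.

In Section \ref{sec gap}, let $x$ and $y$ correspond to families of degrees $\ell$ and $\ell'$. The only exceptional map on the boundary of a connectedness locus is still $z^2-2$. So the proof of Theorem \ref{rigid} yields $\ell=\ell'$ and $c^{\ell-1}=(c')^{\ell-1}$. In the proof of Proposition \ref{energy}, choose $m,m'$ with $\ell^mp\in[R,\ell R)$ and $(\ell')^{m'}q\in[R,\ell'R)$. If $\ell\ne\ell'$, the proposition then holds with $T=Y$, and Theorem \ref{gap} follows from (H) and (Z) for all nonconstant $x,y$. If $\ell=\ell'$, the proposition holds with $T=\{|x^{\ell-1}-y^{\ell-1}|\ge\eta\}$. We then obtain Theorem \ref{gap} whenever $x^{\ell-1}\ne y^{\ell-1}$, by using the section $x^{\ell-1}-y^{\ell-1}$ of $(x^*L\otimes y^*L)^{\otimes(\ell-1)}$ in place of $x-y$. Its norm is at most $2^\ell$ at the archimedean places and at most $1$ elsewhere.

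In Proposition \ref{prop lower}, let $B$ contain the intersections of $V$ with the finitely many hyperplanes $\{x_i=\zeta x_j\}$ above. In Proposition \ref{prop upper}, define $b_t$ from the expansion of $t$ in base $\ell$, so that \eqref{bt} holds with $(t+1)^{\ell-1}$ in place of $t+1$. Take $\psi=a_m(x_j)$ with $k/\ell_j<\ell_j^m\le k$, and require $k\ge2n^2d\max_i\ell_i$. The remaining steps are unchanged.
\end{proof}

\end{document}
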